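\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\BB}{{\mathbb B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\DDD}{{\mathcal D}}
\newcommand{\HHH}{{\mathcal H}}
\newcommand{\MMM}{{\mathcal M}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\G}{\Gamma}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
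\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\bs}{\backslash}

\title[Exotic maps from ball quotients of dimension four]
{Exotic finite maps from compact ball quotients of dimension four via Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A cocompact arithmetic lattice in $\PU(4,1)$ is shown to have a rigid representation in $\PU(5,5)$ with discrete, Zariski dense image. The representation is induced by a {\em finite} holomorphic map from a compact ball quotient to a locally symmetric variety of dimension 25. Thus superrigidity fails in complex hyperbolic dimension four even for representations that do not come from any variety of smaller dimension. A second example is a holomorphic map between two compact 4-dimensional ball quotients whose image is a hypersurface that is not totally geodesic. It shows that the Cao--Mok theorem on immersions does not extend to generically finite maps from threefolds to fourfolds. Both examples are obtained from Hecke algebras at roots of unity.
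\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $\G$ be a lattice in a noncompact adjoint simple Lie group $L$. We will call a homomorphism from $\G$ to another such group {\em exotic} if its image is Zariski dense and it is not the restriction of a continuous homomorphism of $L$. By the superrigidity theorems of Margulis \cite{Mar} and Corlette \cite{Cor-2}, exotic homomorphisms can occur only for lattices acting on real or complex hyperbolic spaces. In the real case, bending produces them in all dimensions \cite{JM}. In the complex case, $L=\PU(n,1)$, it is a long-standing problem to decide how much of superrigidity survives as $n$ grows, see the survey \cite{F}. Klingler \cite{K} has obtained positive results for representations of small dimension of certain lattices defined by division algebras.

The published counterexamples known to us have $n\leq 3$, and are of two kinds. The first kind consists of the Galois conjugates of nonarithmetic lattices \cite{Mo-1}, \cite{DM}, \cite{Der-2}. Their images are not discrete, and for $n=3$ the lattices in question are not cocompact. The second kind comes from holomorphic maps between ball quotients. Livn\'e \cite{Li} found 2-dimensional ball quotients fibered over hyperbolic curves. Mostow \cite{Mo-1} and Toledo \cite{To} found branched coverings between 2-dimensional ball quotients. Deraux \cite{Der-1} classified the forgetful maps between Deligne--Mostow orbifolds, and obtained examples with 3-dimensional source. Finally, Deroin and March\'e \cite{DeMa} used quantum representations to map a compact 3-dimensional ball quotient onto a 2-dimensional one.

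Thus, for cocompact lattices, each of these examples either lives on a curve or a surface, or is pulled back from one by a fibration. This leaves room for a weak form of superrigidity: in higher dimension, every exotic representation of a cocompact lattice might come from a variety of smaller dimension.

In the present article we disprove this weak form for $n=4$. We construct a cocompact arithmetic lattice $\G_1\subset\PU(4,1)$ and a locally rigid representation $\rho_1:\G_1\to\PU(5,5)$ whose image is Zariski dense and is contained in an arithmetic lattice. After passing to subgroups of finite index, $\rho_1$ is induced by a finite holomorphic map of locally symmetric varieties. Consequently, $\rho_1$ has infinite image on the fundamental group of every subvariety of positive dimension (Theorem \ref{main}).

The same method gives a second example, in which the target is again a ball quotient. It is a holomorphic map of rank 3 between two compact ball quotients of dimension 4, with Zariski dense monodromy (Theorem \ref{second}). Cao and Mok \cite{CM} proved that a holomorphic immersion of a compact $n$-dimensional ball quotient into an $m$-dimensional one is totally geodesic if $2\leq n\leq m\leq 2n-1$. Restricting our map to a divisor, we see that for $(n,m)=(3,4)$ it does not suffice to assume that the map is an immersion at the generic point (Corollary \ref{cao-mok}).

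Both lattices belong to Mostow's list \cite{Mo-2}. They are quotients of braid groups, and we check that two irreducible modules over Hecke algebras satisfy their defining relations. These modules are rigid, so by Simpson's theory they carry variations of Hodge structure. The Hodge numbers can be read off at a fixed point of a finite subgroup. The finiteness of the first map comes from a symmetry: $\rho_1$ is fixed by the composition of duality with an involution of the ball quotient, and this forces the Hodge class to be proportional to the K\"ahler class.

Several of these ingredients have appeared before. The module used in the second example is the 5-dimensional representation which Jones \cite{J}, Section 10, showed to descend to the mapping class group of the 6-punctured sphere. Its specializations at roots of unity were used by Stylianakis \cite{St} to study quotients by powers of half-twists; see also \cite{Mas}. The passage from rigidity to Hodge structures was applied to quantum representations by Godfard \cite{Go}. Our proof of Zariski density is an elementary instance of the two-eigenvalue method of \cite{FLW}.

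Neither of our representations is injective, and we obtain no example with $n\geq 5$; see the remarks at the end of the paper.

\section{Definition and basic properties of the lattices $\G_1$, $\G_2$}
\label{lattices}

Let $\BB$ be the unit ball in $\CC^4$ and $\omega$ its Bergman K\"ahler form. By a compact ball quotient we mean the quotient of a ball by a torsion-free cocompact lattice. We will use two systems of seven weights with sum 2:
$$
\mu^{(1)}=\tfrac1{12}(2,2,2,2,2,7,7),\qquad
\mu^{(2)}=\tfrac1{10}(3,3,3,3,3,3,2).
$$
The first $m_j$ weights of $\mu^{(j)}$ are equal, where $m_1=5$, $m_2=6$. A point $(x_1,\ldots,x_7)\in(\PP^1)^7$ is {\em stable} if every set of coinciding coordinates has total weight $<1$. Let $X_j$ be the quotient of the stable locus by $\PGL_2\times S_{m_j}$. No partial sum of the weights is equal to 1, so $X_j$ is a normal projective variety of dimension 4. Let $U_j\subset X_j$ be the open set of configurations of distinct points having trivial stabilizer.

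For $j=1$, the points $x_6,x_7$ never coincide, and we put them at $0,\infty$. The complement of $U_1$ consists of three irreducible divisors and one more point, which represents the regular pentagon. The divisors are the locus $\Delta$ where two of $x_1,\ldots,x_5$ coincide, and the loci $D_0$, $D_\infty$ where one of them is $0$, resp. $\infty$.

For $j=2$, we put $x_7$ at $\infty$. The complement of $U_2$ consists of the two analogous divisors $\Delta$, $D_\infty$ and of the configurations with a rotational symmetry, which form a set of dimension 2.

The numbers $(1-\mu_a-\mu_b)^{-1}$, taken over the pairs with $\mu_a+\mu_b<1$, are $\frac32$ and $4$ for $j=1$, and $\frac52$ and $2$ for $j=2$. The half-integers occur only when $a,b\leq m_j$, so Mostow's condition $\Sigma$INT is satisfied. The results of \cite{DM}, \cite{Mo-2} (see also \cite{Th} and \cite{Lo}) specialize to the following statement.

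\begin{theorem}[Deligne--Mostow, Mostow]\label{DM}
For $j=1,2$, there exist a homomorphism $h_j:\pi_1(U_j)\to\PU(4,1)$ and an $h_j$-equivariant local biholomorphism from the universal cover of $U_j$ to $\BB$ with the following properties:

(i) The image $\G_j$ of $h_j$ is a cocompact lattice.

(ii) The induced map $U_j\to\G_j\bs\BB$ extends to an isomorphism $X_j\simeq\G_j\bs\BB$.

(iii) The images under $h_1$ of the meridians of $\Delta,D_0,D_\infty$ are complex reflections of orders $3,4,4$. The images under $h_2$ of the meridians of $\Delta,D_\infty$ are complex reflections of orders $5,2$.
\end{theorem}

Both lattices are arithmetic by the criterion of \cite{DM}, Section 12. Indeed, the fractional parts of the entries of $5\mu^{(1)}$, as well as those of $3\mu^{(2)}$, add up to 6, so the Galois conjugate Hermitian forms are definite.

Let $A_1$ be the fundamental group of the space of 5-element subsets of $\CC^*$. It is the Artin group of type $B_5$ \cite{Br}. Its generators are the half-twists $\sigma_1,\ldots,\sigma_4$ and the loop $t$ of the first point around $0$. Its relations are the braid relations between the $\sigma_k$ together with
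$$
t\sigma_1t\sigma_1=\sigma_1t\sigma_1t,\qquad t\sigma_k=\sigma_kt\quad(k\geq2).
$$
Let $A_2$ be the ordinary braid group on 6 strands, with generators $\sigma_1,\ldots,\sigma_5$. In order to treat the two cases together, we set $t=1$ in $A_2$. In both groups, all the $\sigma_k$ are conjugate. We write
$$
t_k=\sigma_{k-1}\cdots\sigma_1\,t\,\sigma_1\cdots\sigma_{k-1}\quad(1\leq k\leq m_j),
\qquad t_\infty=t_{m_j}^{-1}.
$$
Thus $t_\infty$ is the loop of the last point around $\infty$.

\begin{lemma}\label{presentation}
There are central elements $z_j\in A_j$ such that
$$
\G_1=A_1/\langle\!\langle z_1,\ \sigma_1^3,\ t^4,\ t_\infty^4\rangle\!\rangle,\qquad
\G_2=A_2/\langle\!\langle z_2,\ \sigma_1^5,\ t_\infty^2\rangle\!\rangle,
$$
where the double brackets denote the normal closure.
\end{lemma}

\begin{proof}
Remove the configurations with a rotational symmetry from the space of $m_j$-element subsets of $\CC^*$, resp. $\CC$. They have codimension $\geq2$, so the fundamental group is still $A_j$. What remains is a principal bundle over $U_j$ under $\CC^*$, resp. under the affine group of $\CC$. Hence $\pi_1(U_j)=A_j/\langle z_j\rangle$, where the central element $z_j$ is the full rotation. The meridians of $\Delta,D_0,D_\infty$ are represented by $\sigma_1,t,t_\infty$.

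Let $p:\BB\to X_j$ be the quotient map and $\BB^\circ=p^{-1}(U_j)$. By Theorem \ref{DM}, $p$ is a local biholomorphism on $\BB^\circ$. So $\BB^\circ\to U_j$ is a connected unramified Galois covering, and $\ker h_j=\pi_1(\BB^\circ)$. As $\BB$ is simply connected, $\pi_1(\BB^\circ)$ is normally generated by the meridians of the divisorial components of $\BB\setminus\BB^\circ$. Each of them projects to a conjugate of a power of a meridian in $U_j$. This power lies in $\ker h_j$, so its exponent is a multiple of the order given in Theorem \ref{DM} (iii).
\end{proof}

The map $x\mapsto1/x$ acts on the subsets of $\CC^*$ and induces an involution $\iota$ of $X_1$. It also induces an automorphism $\iota_*$ of $A_1$, defined up to conjugation, which sends $\sigma_1$ to a conjugate of $\sigma_1$ and $t$ to a conjugate of $t_\infty$.

\begin{lemma}\label{iota}
(i) The involution $\iota$ lifts to an element $\tilde\iota\in\PU(4,1)$ normalizing $\G_1$. Up to an inner automorphism, conjugation by $\tilde\iota$ acts on $\G_1$ as $\iota_*$.

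(ii) $\dim H^2(X_j,\RR)=2$ for $j=1,2$, and the $\iota$-invariant part of $H^2(X_1,\RR)$ is $1$-dimensional.
\end{lemma}

\begin{proof}
(i) The involution preserves $U_1$ and $\Delta$ and exchanges $D_0$ with $D_\infty$. By Lemma \ref{presentation}, it preserves $\ker h_1$. Hence it lifts to an automorphism of $\BB^\circ$ acting on the Galois group as stated. This lift and its inverse are bounded holomorphic maps. By the Riemann extension theorem and the maximum principle, they extend to mutually inverse automorphisms of $\BB$.

(ii) Represent $x_1,\ldots,x_5$ as the roots of $\sum_{k=0}^5a_kx^k$. Stability means that at most two roots are at $0$ and at most two at $\infty$. Thus $X_1=W_1/G_1$, where
$$
W_1=\{a\in\CC^6\mid(a_0,a_1,a_2)\neq0,\ (a_3,a_4,a_5)\neq0\}
$$
and $G_1=(\CC^*)^2$ acts on $a_k$ by the character $\chi_k(u,v)=uv^k$.

Similarly, $X_2=W_2/G_2$ with $G_2=\GL_2\times\CC^*$. Here $W_2\subset\CC^7\times\CC^2$ consists of the pairs formed by a nonzero binary sextic without roots of multiplicity $\geq4$ and a nonzero vector which is not a root of multiplicity $\geq 3$.

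In both cases, $W_j$ is the complement of a subvariety of codimension $\geq2$ in a vector space, so it is 2-connected. The action of $G_j$ is proper, with finite stabilizers. Therefore
$$
H^2(X_j,\RR)=H^2_{G_j}(W_j,\RR)=H^2(BG_j,\RR),
$$
which is the real span of the characters of $G_j$ and has dimension 2. Finally, $\iota$ is given by $a_k\leftrightarrow a_{5-k}$, so it exchanges the two elements of the basis $\chi_0,\chi_5$.
\end{proof}

\section{The representations $\rho_1$, $\rho_2$}
\label{representations}

We first recall the facts on Hecke algebras that we need. Let $q,Q\in\CC^*$. Denote by $\HHH_1(q,Q)$ the quotient of $\CC[A_1]$ by the relations
$$
(\sigma_k-q)(\sigma_k+1)=0,\qquad(t-1)(t-Q)=0,
$$
and by $\HHH_2(q)$ the quotient of $\CC[A_2]$ by the first of these relations. Assume that $q^k\neq1$ for $1\leq k\leq m_j$ and, if $j=1$, that $Q$ is not an integer power of $q$. Then the following assertions hold, see \cite{Ho}, \cite{AK}, \cite{Ar}, \cite{DJM} and \cite{GP}, Chapters 7--10.

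\smallskip
(a) $\HHH_j$ is a finite-dimensional semisimple algebra. Its simple modules are indexed by the pairs of Young diagrams $(\alpha,\beta)$ with $|\alpha|+|\beta|=m_j$, where $\beta=\varnothing$ if $j=2$. The module of $(\alpha,\beta)$ has a basis $(v_T)$ indexed by the standard fillings $T$ of the pair by $1,\ldots,m_j$.

(b) The element $q^{1-k}t_k$ acts on $v_T$ by a scalar $r_k(T)$. If $k$ stands in row $a$ and column $b$, then $r_k(T)=q^{b-a}$ for a box of $\alpha$, and $r_k(T)=Qq^{b-a}$ for a box of $\beta$. The sequence $(r_k(T))_k$ determines $T$. The coefficient of $v_T$ in $\sigma_kv_T$ is
\begin{equation}\label{diagonal}
\frac{(q-1)\,r_{k+1}(T)}{r_{k+1}(T)-r_k(T)}.
\end{equation}

(c) In a suitable basis of a simple module, $A_j$ acts by matrices with entries in $\ZZ[q^{\pm1},Q^{\pm1}]$ if $j=1$, and in $\ZZ[q^{\pm1}]$ if $j=2$.

(d) The restriction of a simple module to the subalgebra generated by some of the $\sigma_k$ decomposes in the same way as for the corresponding Weyl groups.

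\begin{definition}
Let $V_1$ be the simple module over $\HHH_1(e^{\pi i/3},i)$ indexed by $((2,2),(1))$. Let $V_2$ be the simple module over $\HHH_2(e^{3\pi i/5})$ indexed by $(3,3)$.
\end{definition}

We have $\dim V_1=10$ and $\dim V_2=5$. On $V_1$, the eigenvalues of $t$ are $1$ and $i$, with multiplicities $8$ and $2$. On $V_2$, the eigenvalues of $\sigma_1$ are $q$ and $-1$, with multiplicities $3$ and $2$. Set $e_1=3$, $e_2=5$. Then $-q$ is a primitive $e_j$-th root of unity, and $\sigma_k^{e_j}=-1$ on $V_j$.

\begin{proposition}\label{basic}
(i) The action of $A_j$ on $\PP(V_j)$ factors through a homomorphism $\rho_j:\G_j\to\PGL(V_j)$. Moreover, $\rho_2(t_\infty)=1$.

(ii) The image of $\rho_j$ is not relatively compact.

(iii) There is a finite subgroup $F_j\subset\G_j$ under which $V_j$ is the direct sum of two irreducible subspaces. Their dimensions are $5,5$ for $j=1$ and $4,1$ for $j=2$.
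\end{proposition}

\begin{proof}
(i) We check that the relators of Lemma \ref{presentation} act by scalars. This holds for $z_j$ by Schur's lemma, and we have just seen it for $\sigma_1^{e_j}$ and $t^4$. In a standard filling of $((2,2),(1))$, the number 5 stands either in the lower right corner of the square or in the single box. Hence $q^{-4}t_5$ is diagonal with eigenvalues $1$ and $i$, of multiplicities $8$ and $2$, and $t_\infty^4$ is scalar. In a standard filling of $(3,3)$, the position of 6 is fixed, so $t_\infty$ itself is scalar.

(ii) The determinants of the generators have absolute value 1. So if the image were relatively compact, $A_j$ would preserve a positive definite Hermitian form on $V_j$. By (b), the basis $(v_T)$ would be orthogonal, and all the numbers (\ref{diagonal}) would have absolute value $\leq1$.

For $j=1$, take $k=2$ and the filling with $1,2$ in the first row of the square and $3$ in the single box. For $j=2$, take $k=3$ and the filling with first row $1,2,3$. The absolute values of (\ref{diagonal}) are respectively
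$$
\frac{|q-1|}{|i-q|}=\frac{\sin(\pi/6)}{\sin(\pi/12)}>1,\qquad
\frac{|q-1|}{|q^{-1}-q^2|}=\frac{\sin(3\pi/10)}{\sin(\pi/10)}>1.
$$

(iii) Take $F_1=\langle\sigma_1,\ldots,\sigma_4\rangle$ and $F_2=\langle\sigma_1,\sigma_2,\sigma_4,\sigma_5\rangle$. By Coxeter's theorem \cite{Cox}, the braid group on $m$ strands modulo $\sigma_1^e$ is finite if $\frac1m+\frac1e>\frac12$. The cases $(m,e)=(5,3)$ and $(3,5)$ show that $F_1$ and $F_2$ are finite. By (d), the decompositions are those given by
\begin{align*}
\operatorname{Ind}_{S_4}^{S_5}(2,2)&=(3,2)\oplus(2,2,1),\\
(3,3)|_{S_3\times S_3}&=\bigl((2,1)\boxtimes(2,1)\bigr)\oplus\bigl((3)\boxtimes(3)\bigr).\qedhere
\end{align*}
\end{proof}

For a projective representation $\rho$ of $\G_1$, let $\rho^\vee$ be its contragredient, and let $\rho^\iota(\gamma)=\rho(\tilde\iota\gamma\tilde\iota^{-1})$. The next lemma says in particular that the class of $\rho_1$ is a fixed point of the involution $\rho\mapsto(\rho^\iota)^\vee$.

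\begin{lemma}\label{selfdual}
(i) $\rho_1^\iota$ is isomorphic to $\rho_1^\vee$.

(ii) $\Tr\Ad\rho_1(\gamma)\in\ZZ$ for all $\gamma\in\G_1$, where $\Ad$ is the adjoint action on $\mathfrak{sl}(V_1)$.
\end{lemma}

\begin{proof}
Let $Q=\pm i$. We will say that an irreducible 10-dimensional representation of $A_1$ is {\em of type} $Q$ if $\sigma_1$ and $t$ are diagonalizable, $\sigma_1$ has two eigenvalues whose ratio is a primitive cube root of unity, and $t$ has eigenvalues $c$, $cQ$ with multiplicities $8$, $2$ for some $c\in\CC^*$.

We claim that all the representations of type $Q$ are projectively isomorphic. A character of $A_1$ can take arbitrary nonzero values on $\sigma_1$ and $t$. After a twist by a character, a representation of type $Q$ therefore becomes a simple module over $\HHH_1(e^{\pi i/3},Q)$. Let $(\alpha,\beta)$ be its index. By (b), the multiplicity of the eigenvalue $Q$ of $t$ is the fraction $|\beta|/5$ of the dimension, so $|\beta|=1$. Then $\alpha$ has 4 boxes and exactly two standard fillings, so $\alpha=(2,2)$. This proves the claim.

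(i) The dual of $V_1$ is of type $-i$. So is the pullback of $V_1$ by $\iota_*$, by the computation of the eigenvalues of $t_5=t_\infty^{-1}$ in the proof of Proposition \ref{basic}.

(ii) For $g\in\GL(V_1)$, we have $\Tr\Ad g=\Tr(g)\Tr(g^{-1})-1$. By (c), the traces in question lie in $\ZZ[e^{\pi i/6}]$. Every Galois conjugate of $V_1$ is of type $i$ or $-i$, so it is projectively isomorphic to $V_1$ or to its dual. These two have the same adjoint traces. Hence the traces are Galois invariant algebraic integers.
\end{proof}

\begin{proposition}\label{dense}
The image of $\rho_j$ is Zariski dense in the complex algebraic group $\PGL(V_j)$.
\end{proposition}

\begin{proof}
Write $V=V_j$, $e=e_j$. Let $H\subset\GL(V)$ be the Zariski closure of the group generated by the image of $A_j$ and the scalars. It acts irreducibly, so it is reductive.

First, $H$ is primitive. Suppose that it permutes transitively the summands of a decomposition of $V$ into $l\geq2$ subspaces. As $\sigma_k^e$ is scalar and $e$ is prime, each cycle of $\sigma_k$ on the set of summands has length $1$ or $e$. A cycle of length $e\geq3$ would give $e$ distinct eigenvalues, while $\sigma_k$ has only two. So all the $\sigma_k$ preserve each summand, and $t$ permutes the summands cyclically. Then the spectrum of $t$, with multiplicities, is invariant under multiplication by the $l$-th roots of unity, which is false.

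Next, for $j=1$, $H$ preserves no tensor decomposition $V=\CC^2\otimes\CC^5$. Otherwise $\sigma_1=a\otimes b$, with $a^3$ and $b^3$ scalar. If neither $a$ nor $b$ is scalar, then $\sigma_1$ has three eigenvalues. So $\sigma_1$ is scalar on one of the factors, and the same is true of its conjugates $\sigma_k$. An eigenvector of $t$ in this factor then defines a proper invariant subspace of $V$, a contradiction.

By primitivity, $V$ is isotypic under the identity component $H^\circ$, so the center of $H^\circ$ consists of scalars. The derived group $S$ of $H^\circ$ is nontrivial, for $\rho_j$ has infinite image by Proposition \ref{basic} (ii). If $S$ were reducible on $V$, or not almost simple, we would have $\dim V=10$ and a tensor decomposition as above. So the Lie algebra of $S$ is simple and $V$ is an irreducible module over it. Apart from the standard module of $\mathfrak{sl}(V)$, the irreducible modules of dimension 5 or 10 are, up to duality:

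\smallskip
1) self-dual modules over $\mathfrak{sl}_2$, $\mathfrak{so}_5$, $\mathfrak{so}_{10}$ or $\mathfrak{sp}_{10}$;

2) the 10-dimensional modules $S^3\CC^3$, $S^2\CC^4$, $\wedge^2\CC^5$.
\smallskip

In case 1), $H$ preserves a nondegenerate bilinear form up to a factor. The spectrum of each element of $H$ is then invariant under $x\mapsto c/x$ for some $c$. If there are exactly two eigenvalues and their multiplicities differ, their squares must both be equal to $c$. This fails for $t$ on $V_1$ and for $\sigma_1$ on $V_2$.

In case 2), the module is not self-dual, so the normalizer of $S$ is the image of $\GL_3$, $\GL_4$ or $\GL_5$. Thus $t$ comes from a diagonalizable matrix with eigenvalues $x,y,z,\ldots$, and we may assume $x\neq y$. Among the ten eigenvalues of $t$ there are three disjoint pairs with ratio $x/y$, namely
\begin{gather*}
(x^3,x^2y),\ (xy^2,y^3),\ (xz^2,yz^2);\qquad
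(x^2,xy),\ (xz,yz),\ (xu,yu);\\
(xz,yz),\ (xu,yu),\ (xv,yv)
\end{gather*}
in the three respective cases. Hence no eigenvalue has multiplicity $8$, again a contradiction. We conclude that $S=\SL(V)$.
\end{proof}

\begin{lemma}\label{rigid}
$\rho_j$ is locally rigid, that is, every homomorphism $\rho':\G_j\to\PGL(V_j)$ sufficiently close to $\rho_j$ is conjugate to it.
\end{lemma}

\begin{proof}
The generators $\sigma_k,t$ have finite order in $\G_j$. So the image of each of them under $\rho'$ is conjugate to its image under $\rho_j$ by an element close to 1. We can therefore lift these images to matrices which are close to the original ones and individually conjugate to them. The lifts satisfy the quadratic relations of $\HHH_j$. They satisfy the relations of $A_j$ up to scalar factors. Taking determinants, we see that these factors are roots of unity of order dividing $\dim V_j$. As they are close to 1, they are equal to 1.

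We have obtained an $\HHH_j$-module close to $V_j$. A finite-dimensional semisimple algebra has finitely many modules of a given dimension, and they are distinguished by their characters. Hence this module is isomorphic to $V_j$.
\end{proof}

\section{The period maps of $\rho_1$, $\rho_2$}
\label{periods}

Let $Y$ be a connected smooth projective variety, and $\MMM$ the moduli space of semisimple representations $\pi_1(Y)\to\GL_N(\CC)$, with its classical topology. By the work of Corlette and Simpson (\cite{Cor-1}, \cite{Sim-1}, Section 4, and \cite{Sim-2}), rescaling the Higgs field defines a continuous action of $\CC^*$ on $\MMM$. This action preserves irreducibility and triviality of the determinant, and it commutes with the automorphisms of $Y$. Its fixed points are exactly the monodromy representations of polarized complex variations of Hodge structure. Further, an irreducible local system on $Y$ underlies at most one such variation, up to a shift of the indices and a rescaling of the polarization (\cite{De}, Proposition 1.13).

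We do not know that $\rho_j$ remains rigid on a torsion-free subgroup of finite index, so we need an equivariant version of Simpson's argument. For a Hermitian form of signature $(a,b)$, we denote by $\DDD_{a,b}$ the bounded symmetric domain of its maximal positive subspaces. We do not distinguish between the isomorphic domains $\DDD_{a,b}$ and $\DDD_{b,a}$.

\begin{proposition}\label{hodge}
Let $\G\subset\PU(4,1)$ be a cocompact lattice and $\rho:\G\to\PGL(V)$ a locally rigid homomorphism whose image is Zariski dense and not relatively compact. Assume that, under some finite subgroup $F\subset\G$, $V$ is the sum of two irreducible subspaces of dimensions $a$ and $b$. Then the following assertions hold:

(i) There is a Hermitian form of signature $(a,b)$ on $V$ such that $\rho(\G)\subset\PU(a,b)$, and there is a nonconstant $\rho$-equivariant holomorphic map $\phi:\BB\to\DDD_{a,b}$.

(ii) Let $\lambda_\rho$ be the pullback of the Bergman K\"ahler form by the map $\phi$ constructed below. Then $\lambda_\rho$ depends only on the isomorphism class of $\rho$, and $\lambda_{\rho^\vee}=\lambda_\rho$. If $u\in\PU(4,1)$ normalizes $\G$, then the form associated to $\gamma\mapsto\rho(u\gamma u^{-1})$ is $u^*\lambda_\rho$.

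(iii) $\phi(\BB)$ is not contained in any proper complete totally geodesic submanifold of $\DDD_{a,b}$.
\end{proposition}

\begin{proof}
(i) Let $N=\dim V$, and let $\hat G\subset\SL(V)$ be the preimage of $\rho(\G)$. It is finitely generated, so by Selberg's lemma it has a torsion-free normal subgroup $G'$ of finite index. This subgroup injects into $\PGL(V)$. Choose a torsion-free normal subgroup $\G'\subset\G$ of finite index such that $\rho(\G')$ lies in the image of $G'$, and let $r:\G'\to G'$ be the lift of $\rho$. By Zariski density, $r$ is irreducible. If $\gamma\in\G$ and $g\in\hat G$ lies over $\rho(\gamma)$, then
\begin{equation}\label{intertwine}
r(\gamma x\gamma^{-1})\,g=g\,r(x)\qquad\mbox{for all }x\in\G'.
\end{equation}
Thus for $Y=\G'\bs\BB$, the point $[r]\in\MMM$ is fixed by $\G/\G'$. So are the points $s\cdot[r]$, $s\in\CC^*$.

The projection to $\MMM$ is open on the set of irreducible representations. Hence we can choose representatives $r_s$ of $s\cdot[r]$ which tend to $r$ as $s\to1$. For each $\gamma$, the linear system (\ref{intertwine}) with $r_s$ in place of $r$ has an invertible solution $g$, and by Schur's lemma its space of solutions is 1-dimensional. The class $\rho_s(\gamma)\in\PGL(V)$ of this solution therefore tends to $\rho(\gamma)$. By uniqueness, $\rho_s$ is a homomorphism of $\G$ which extends the projectivization of $r_s$.

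As $\rho$ is locally rigid, $\rho_s$ is conjugate to $\rho$ for $s$ near 1. So $r_s\simeq r\otimes\chi_s$ for a character $\chi_s$ of $\G'$, and $\chi_s^N=1$, for both determinants are trivial. There are finitely many such characters. By continuity, $s\cdot[r]=[r]$ for $s$ near 1, and hence for all $s$.

Thus $r$ underlies a polarized complex variation of Hodge structure. We write its pullback to $\BB$ as a family of decompositions $V=\bigoplus_kV^k_z$, $z\in\BB$. They are orthogonal for an $r$-invariant Hermitian form $\psi$, and $(-1)^k\psi$ is positive on $V^k_z$. For $\gamma,g$ as in (\ref{intertwine}), the subspaces $g^{-1}V^k_{\gamma z}$ define another variation on the same local system, with the same Hodge numbers. By uniqueness,
\begin{equation}\label{equivariance}
V^k_{\gamma z}=\rho(\gamma)V^k_z\qquad\mbox{for all }\gamma\in\G.
\end{equation}

The finite group $F$ has a fixed point $z_0\in\BB$. By (\ref{equivariance}), the subspaces $V^k_{z_0}$ are $F$-invariant, so at most two of them are nonzero. If only one were nonzero, $\psi$ would be definite and $\rho(\G)$ would be relatively compact. So exactly two are nonzero, and their dimensions are $a$ and $b$.

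Let $k$ be the larger of the two indices; after a shift we may assume it even. Then $\phi(z)=V^k_z$ depends holomorphically on $z$, and it is not constant, as $r$ is irreducible. By Griffiths transversality, the other index is $k-1$. Hence $\phi(z)$ is a maximal positive subspace for $\psi$. Finally, for $g\in\hat G$, the form $g^*\psi$ is $r$-invariant, so it is a real multiple of $\psi$. The factor is positive by (\ref{equivariance}), and $\rho(\G)\subset\PU(a,b)$.

(ii) Any two choices of the lift $r$ agree on a subgroup of finite index, on which they are still irreducible. So the Hodge decomposition does not depend on the choices, up to a shift. For $\rho^\vee$ we obtain the dual variation, whose period map sends $z$ to the annihilator of $\phi(z)$. Passing to the annihilator is a biholomorphism between the two domains, and it preserves their Bergman forms. For $\gamma\mapsto\rho(u\gamma u^{-1})$ we obtain the period map $\phi\circ u$.

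(iii) The smallest complete totally geodesic submanifold containing $\phi(\BB)$ is $\rho(\G)$-invariant and has positive dimension. Let $\mathfrak m$ be its tangent space at some point, viewed as a subspace of $\mathfrak p$ in the Cartan decomposition $\mathfrak{su}(a,b)=\mathfrak k\oplus\mathfrak p$. The Lie algebra $[\mathfrak m,\mathfrak m]\oplus\mathfrak m$ of the group generated by the transvections of this submanifold is $\rho(\G)$-invariant. By Zariski density it is a nonzero ideal, so $\mathfrak m=\mathfrak p$.
\end{proof}

By Propositions \ref{basic}, \ref{dense} and Lemma \ref{rigid}, the hypotheses are satisfied by $\rho_1$ and $\rho_2$. We obtain:

\begin{corollary}\label{maps}
We have $\rho_1(\G_1)\subset\PU(5,5)$ and $\rho_2(\G_2)\subset\PU(4,1)$, and there are nonconstant equivariant holomorphic maps
$$
\phi_1:\BB\longrightarrow\DDD_{5,5},\qquad\phi_2:\BB\longrightarrow\DDD_{4,1}\simeq\BB.
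$$
\end{corollary}

We set $\lambda_j=\lambda_{\rho_j}$. It is a closed, semipositive, $\G_j$-invariant $(1,1)$-form, whose rank at each point is the rank of $d\phi_j$. The invariant forms on $\BB$ compute the real cohomology of $X_j$, so $\lambda_j$ and $\omega$ define classes in $H^2(X_j,\RR)$. As $\phi_j$ is not constant,
\begin{equation}\label{positive}
\int_{X_j}\lambda_j\wedge\omega^3>0.
\end{equation}

\section{The finite map associated to $\rho_1$}

\begin{theorem}\label{main}
The representation $\rho_1:\G_1\to\PU(5,5)$ of the cocompact arithmetic lattice $\G_1\subset\PU(4,1)$ has the following properties:

(i) It is locally rigid and has Zariski dense image. It does not agree with a continuous homomorphism of $\PU(4,1)$ on any subgroup of finite index.

(ii) Its image is contained in an arithmetic lattice $\Lambda\subset\PU(5,5)$, and in particular is discrete.

(iii) Let $\Lambda'\subset\Lambda$ and $\G'\subset\rho_1^{-1}(\Lambda')$ be torsion-free subgroups of finite index, and $Y=\G'\bs\BB$. Then $\phi_1$ induces a finite holomorphic map
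$$
f:Y\longrightarrow\Lambda'\bs\DDD_{5,5},
$$
whose image lies in no proper totally geodesic subvariety.

(iv) For every nonconstant morphism $Z\to Y$ from a connected smooth projective variety, the image of $\pi_1(Z)$ under $\rho_1$ is infinite.
\end{theorem}

\begin{proof}
(i) The first assertion is Lemma \ref{rigid} together with Proposition \ref{dense}. Subgroups of finite index also have Zariski dense image. If a continuous extension existed, the Lie algebra of its image would thus be a nonzero ideal of $\mathfrak{su}(5,5)$. This is impossible, as $\dim\PU(4,1)=24<99$.

(ii) Let $\mathfrak g=\mathfrak{su}(5,5)$, and let $\OOO\subset\End_\RR\mathfrak g$ be the $\ZZ$-span of $\Ad\rho_1(\G_1)$. The action of $\G_1$ on $\mathfrak g$ is absolutely irreducible, so by Burnside's theorem $\OOO$ contains a basis of $\End_\RR\mathfrak g$. By Lemma \ref{selfdual} (ii), the nondegenerate form $\Tr(xy)$ takes integer values on $\OOO$. Hence $\OOO$ is contained in the $\ZZ$-span of the dual basis, and it is a lattice in $\End_\RR\mathfrak g$.

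Left multiplication by $\Ad g$ is a faithful representation of $\PGL(V_1)$ on $\OOO\otimes\CC$. Its image is the Zariski closure of a subgroup of $\GL(\OOO)$, so it is defined over $\QQ$. The identity component of its group of real points is $\PU(5,5)$. By the theorem of Borel and Harish-Chandra \cite{BH},
$$
\Lambda=\{g\in\PU(5,5)\mid(\Ad g)\,\OOO=\OOO\}
$$
is an arithmetic lattice. It contains $\rho_1(\G_1)$.

(iii) By Lemma \ref{selfdual} (i) and Proposition \ref{hodge} (ii),
$$
\tilde\iota^{\,*}\lambda_1=\lambda_{\rho_1^\iota}=\lambda_{\rho_1^\vee}=\lambda_1.
$$
The form $\omega$ is also $\tilde\iota$-invariant. By Lemma \ref{iota} (ii), $[\lambda_1]=c[\omega]$ in $H^2(X_1,\RR)$, and $c>0$ by (\ref{positive}). The same equality holds on $Y$. So for each irreducible curve $C\subset Y$ we have
$$
\int_C\lambda_1=c\int_C\omega>0,
$$
and $f$ does not contract $C$. As $Y$ is projective, all the fibers of $f$ are finite. The last assertion follows from Proposition \ref{hodge} (iii).

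(iv) If the image were finite, it would be trivial, for $\Lambda'$ is torsion-free. The composition $Z\to Y\to\Lambda'\bs\DDD_{5,5}$ would then lift to a holomorphic map from $Z$ to a bounded domain, and would be constant. This contradicts (iii).
\end{proof}

Part (iv) applies, in particular, to a resolution of a component of the general fiber of any rational map from a finite cover of $Y$ to a variety of dimension $\leq3$. So $\rho_1$ is not pulled back from a variety or an orbifold of smaller dimension, even after a finite cover.

\section{The map associated to $\rho_2$ and further remarks}

\begin{theorem}\label{second}
(i) The image of $\rho_2$ is a Zariski dense subgroup of a cocompact arithmetic lattice $\Lambda\subset\PU(4,1)$.

(ii) Let $\Lambda'\subset\Lambda$ and $\G'\subset\rho_2^{-1}(\Lambda')$ be torsion-free subgroups of finite index. Then $\phi_2$ induces a holomorphic map
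$$
f:\G'\bs\BB\longrightarrow\Lambda'\bs\BB
$$
of compact $4$-dimensional ball quotients, whose image is a hypersurface that is not totally geodesic.
\end{theorem}

\begin{proof}
(i) The density is Proposition \ref{dense}. Let $\zeta=e^{2\pi i/5}$. By (c) of Section \ref{representations}, we may assume that $A_2$ acts on $V_2$ by matrices over $\ZZ[\zeta]$. By Corollary \ref{maps}, these matrices preserve a Hermitian form $\psi$ of signature $(4,1)$ up to positive factors. The factors are 1, as the determinants have absolute value 1. The invariance of a Hermitian form is a system of linear equations over $\QQ(\sqrt5)$, and its solution is unique up to a real factor. So we may take $\psi$ with coefficients in $\QQ(\zeta)$.

A Galois automorphism which changes the sign of $\sqrt5$ transforms $V_2$ into the module $(3,3)$ over $\HHH_2(e^{\pm\pi i/5})$. This module is unitary by \cite{W}. Hence the conjugate of $\psi$ is definite. It follows that the group $\mathrm U(\psi,\ZZ[\zeta])$ projects to a cocompact arithmetic lattice $\Lambda$ in $\PU(4,1)$.

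(ii) Let $M=\PP^6/\!/\SL_2$ be the moduli space of semistable binary sextics, a projective threefold. In a stable configuration, at most three of $x_1,\ldots,x_6$ coincide. So forgetting $x_7$ defines a surjective morphism $\pi:X_2\to M$.

A general fiber $C$ of $\pi$ is the projective line on which $x_7$ varies. The set $C\cap U_2$ is the complement of six points, and its fundamental group is generated by meridians of $D_\infty$. These lie in the kernel of $\rho_2$ by Proposition \ref{basic} (i). Hence each branch of $\phi_2$ over $C\cap U_2$ is single-valued. Being bounded, it is constant. Thus $\phi_2$ has rank $\leq3$, and $[\lambda_2]\cdot C=0$.

Let $\eta\in H^2(X_2,\RR)$ be the pullback of an ample class on $M$. Then $\eta\neq0$ and $\eta\cdot C=0$, while $[\omega]\cdot C>0$. As $H^2(X_2,\RR)$ is 2-dimensional, $[\lambda_2]=c\eta$, and $c\neq0$ by (\ref{positive}). Therefore
$$
\int_{X_2}\lambda_2^3\wedge\omega=c^3\,\eta^3\cdot[\omega]\neq0,
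$$
and the generic rank of $\phi_2$ is 3. The image of $f$ is thus an irreducible hypersurface. If it were totally geodesic, $\phi_2(\BB)$ would lie in a countable union of 3-dimensional subballs, and hence in one of them. This contradicts Proposition \ref{hodge} (iii).
\end{proof}

\begin{corollary}\label{cao-mok}
There exists a generically finite holomorphic map from a compact $3$-dimensional ball quotient to a compact $4$-dimensional ball quotient whose image is not totally geodesic.
\end{corollary}

\begin{proof}
In Theorem \ref{second}, choose $\G'$ normal in $\G_2$. Let $E$ be an irreducible component of the preimage of $D_\infty$ in $\G'\bs\BB$. The Galois covering $\G'\bs\BB\to X_2$ is ramified along $E$ by Theorem \ref{DM} (iii). So $E$ is a component of the fixed locus of a holomorphic isometry. Hence it is smooth and totally geodesic, and it is a compact 3-dimensional ball quotient.

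The map $E\to M$ is surjective, so in the notation of the previous proof, $\int_E\lambda_2^3=c^3\,\eta^3\cdot E\neq0$. Thus $f|_E$ is generically finite, and its image is the hypersurface of Theorem \ref{second} (ii).
\end{proof}

We end with two remarks on the limits of the construction.

\begin{remark}
{\em Kernels.} The kernel of $\rho_2$ contains the reflection $t_\infty$. The representation $\rho_1$ is not injective either. The full twist $\delta=(\sigma_1\cdots\sigma_4)^5$ is the loop corresponding to the collision of five points of total weight $\frac56$, and it has order 6 in $\G_1$. It acts on the two summands $(3,2)$ and $(2,2,1)$ of $V_1$ by $q^{12}$ and $q^8$, so $\rho_1(\delta^3)=1$. As a lattice in $\PU(4,1)$ has no nontrivial finite normal subgroup, both kernels are infinite. In this respect, the map of Theorem \ref{main} resembles the branched coverings of Mostow and Toledo. We do not know whether the images of $\rho_1$ and $\rho_2$ have finite index in the ambient arithmetic lattices.
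\end{remark}

\begin{remark}
{\em Higher dimensions.} Proposition \ref{hodge} and its proof hold for cocompact lattices in $\PU(n,1)$ for every $n$. What restricts us to $n=4$ is the need for a cocompact lattice with a presentation like that of Lemma \ref{presentation}. Our results say nothing on the existence of exotic representations for $n\geq5$.
\end{remark}

\end{document}
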